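\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\Z{{\mathbb Z}}\def\R{{\mathbb R}}\def\Q{{\mathbb Q}}
\def\calA{{\mathcal A}}\def\calC{{\mathcal C}}\def\calP{{\mathcal P}}
\def\grD{{\mathfrak D}}\def\grJ{{\mathfrak J}}\def\grK{{\mathfrak K}}
\def\grM{{\mathfrak M}}\def\grS{{\mathfrak S}}
\def\bfx{{\mathbf x}}
\def\eps{\varepsilon}\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,{\rm d}}

\begin{document}
\title[Entangled systems of diagonal forms]{Random deletion of columns and\\ entangled systems of diagonal forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the non-singular Hasse principle for every system of diagonal equations of degree $k$ whose coefficient matrix loses little rank, on average, when each column is retained with probability $1/(2k)$. The same criterion applies to irrational systems of diagonal inequalities. It requires no general position, and for large systems it is met with $2k+o(1)$ variables per form, the limit set by square-root cancellation. The proofs rest on an inequality, valid for all coefficients, that trades a smooth $k$th power for a linear variable present with probability $1/k$.
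\end{abstract}
\maketitle

\section{Introduction}
The usual treatment of $r$ simultaneous diagonal equations divides the coefficient matrix into non-singular square blocks and applies H\"older's inequality (see \cite{DL,BC}). Each equation is then charged as many variables as it would need on its own. Following the linear bound in Waring's problem of Chow and Dietmann \cite{CD}, and its refinements \cite{Dav,DW}, a single equation of large degree $k$ needs somewhat more than $6k$ variables. Square-root cancellation would permit $2k$. Br\"udern and Wooley showed that the charge can be reduced when the equations are entangled. They handled $r$ cubic equations in general position with $6r+1$ variables \cite{BW2}, and two and three quartic equations with $22$ and $32$ variables \cite{BW1,BW3}. In \cite{BW1} they identified higher degrees as a problem calling for new ideas. Here we measure entanglement by a single number, and exploit it in every degree, for equations and inequalities alike.

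Let $k\ge3$, and let $A$ be a real $r\times s$ matrix with columns $a_1,\dots,a_s$. We consider the system of $r$ forms
$$F(\bfx)=a_1x_1^k+\dots+a_sx_s^k.$$
When $T\subseteq\{1,\dots,s\}$, write $\Delta(T)$ for the codimension in $\R^r$ of the span of the $a_j$ with $j\in T$, and put
$$\grD(A;\theta)=\sum_T\theta^{|T|}(1-\theta)^{s-|T|}\Delta(T).$$
This is the expected shortfall in rank when the columns are retained independently with probability $\theta$. A zero of $F$ is \emph{non-singular} if the Jacobian there has rank $r$, and $|\cdot|$ applied to a vector is the maximum norm.

\begin{theorem}\label{t1}
Suppose that $A$ has integral entries and $\grD(A;1/(2k))\le k^{-12}$. If $F$ has a non-singular zero in every completion of $\Q$, then the number of $\bfx\in\Z^s$ with $|\bfx|\le P$ and $F(\bfx)=0$ is $\gg P^{s-kr}$.
\end{theorem}

\begin{theorem}\label{t2}
Suppose that $\grD(A;1/(2k))\le k^{-12}$, and that the real span of the rows of $A$ contains no non-zero rational vector. If $F$ has a non-singular real zero, then for each $b\in\R^r$ and $\tau>0$ the number of $\bfx\in\Z^s$ with $|\bfx|\le P$ and $|F(\bfx)-b|<\tau$ is $\gg P^{s-kr}$.
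\end{theorem}

Some examples will show the reach of the hypothesis. Put
$$s_0(k,r)=k\bigl(r+5\sqrt{r\log(kr)}+24\log(kr)\bigr).$$
If $A$ is highly non-singular, so that any $r$ columns are independent, then $\Delta(T)=\max\{0,r-|T|\}$. Chernoff's inequality gives $\grD(A;\theta)\le r\exp(-(\theta s-r)^2/(2\theta s))$ for $\theta s\ge r$, whence
\begin{equation}\label{1.1}
\grD(A;\theta)\le k^{-12}\quad\text{whenever}\quad k\theta s\ge s_0(k,r).
\end{equation}
Thus $2s_0(k,r)$ variables suffice. This is $(2+o(1))kr$ as $r/\log k\to\infty$, uniformly in $k$. For quartic forms it is $8r+O(\sqrt{r\log 2r})$, where \cite{BC} requires $12r+1$.

General position is by no means necessary. The value of $\grD$ for a block triangular matrix is at most the sum of its values for the diagonal blocks. Also, $t$ random columns of zeros and ones have expected shortfall at most $2^{r-t}$, as one sees modulo $2$. So for fixed $k$ and $s\ge(2k+\eps)r$, almost all matrices of zeros and ones meet the hypothesis as $r\to\infty$, although none is highly non-singular. Their columns may be rescaled at will.

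When one asks only for many values, the probability $1/(2k)$ may be doubled.

\begin{theorem}\label{t3}
Suppose that $A$ has integral entries and $\grD(A;1/k)\le k^{-12}$. Then $F$ takes $\gg P^{kr}$ distinct values on $\Z^s\cap[1,P]^s$.
\end{theorem}

The conclusion forces $s\ge kr$, so large highly non-singular matrices show that $1/k$ cannot be replaced by any larger number. The method also applies to a single form. We write $\|\cdot\|$ for the distance to the nearest integer.

\begin{theorem}\label{t4}
Let $1,a_1,\dots,a_s$ be real algebraic numbers, linearly independent over $\Q$. Suppose that $r$ is a natural number with $s\ge2s_0(k,r)$, and that $0<\zeta<kr$. Then for each real $b$ there are $\gg P^{s-\zeta}$ points $\bfx\in\Z^s\cap[1,P]^s$ with
$$\|a_1x_1^k+\dots+a_sx_s^k-b\|<P^{-\zeta}.$$
\end{theorem}

One may thus take $\zeta=(\frac12-o(1))s$ as $s/(k\log k)\to\infty$, while no exponent exceeding $s$ can hold for all $b$.

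The limits of these results should be stated. We obtain lower bounds, not asymptotic formulae, and we do not pass below $2kr$ variables in Theorems \ref{t1} and \ref{t2}. For small $r$ the earlier results are stronger. In particular, the conjecture of \cite{BW1} that $17$ variables suffice for two quartic equations is not settled here.

The new ingredient is an estimate for incidences between \emph{arbitrary} finite sets of integers. It implies that adding the $k$th powers of the smooth numbers up to $P$ to a set $D$ yields at least about $P|D|^{1-1/k}$ sums. As in the work of Vaughan \cite{Vau1} and of Chow and Dietmann \cite{CD}, we extract a prime factor $m$ from the variable and work modulo $m^k$. If $D$ is well distributed to this modulus, it splits into much smaller sets. If not, the sum nearly determines $m$. Either outcome pays for the extraction. The estimate takes the place that the inequality of Kawada and Wooley \cite{KW} has in \cite{BW1}, and is of the type called $\ell^p$-improving (compare \cite{HKLMY}). It leads to bounds in $L^p$ with $p$ close to $1$, and we run the circle method in that space. The form of our key inequality is modelled on Samorodnitsky's comparison of noise with erasures on the Boolean cube \cite{Sam}.

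That inequality is stated in \S2 and proved in \S\S3 and 4. We collect estimates for exponential sums and multipliers in \S5, and remove the minor arcs in \S6. The major arcs are treated in \S7, where Theorems \ref{t1}--\ref{t3} are proved, and \S8 deals with Theorem \ref{t4}.

Throughout, $P$ is a large integer, $N=P^k$ and $e(z)=e^{2\pi iz}$. Statements involving $\eps$ are asserted for every $\eps>0$. Unless we say otherwise, implicit constants may depend on $\eps$, on the data in the theorems above, and on the parameters $\delta$ and $L$ of \S2.

\section{Smooth powers and linear variables}
We use a weight similar to that of \cite{CD}. Fix $\delta$ with $0<\delta<1/3$ and an even integer $L\ge16k/\delta$. Put
$$Y=P^\delta\quad\text{and}\quad M=P^{(1-\delta)/L},$$
so that $M^{16k}\le Y$, and let $\calP$ be the set of primes in $(M,M^{1+\delta/2}]$. For $1\le x\le P$, let $\rho(x)$ count the tuples $(m_1,\dots,m_L)\in\calP^L$ whose product $c$ divides $x$. Each such product satisfies $P^{1-\delta}<c\le P^{1-\delta/2}$. We have $\rho(x)\ll1$, and Mertens' theorem shows that $R=\sum_{x\le P}\rho(x)\asymp P$.

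Let $G$ be one of the groups $\Z$, $\R^r$ and $\R/\Z$. For $a\in G$ define
$$K_a\psi(t)=\frac1R\sum_{x\le P}\rho(x)\psi(t-x^ka)\quad\text{and}\quad U_a\psi(t)=\frac1N\sum_{n=1}^N\psi(t-na).$$
These operators commute with one another. We fix conjugate exponents by putting
$$p'=40k\quad\text{and}\quad 1/p+1/p'=1.$$

\begin{theorem}\label{t2.1}
Let $a_1,\dots,a_n\in G$. For $T\subseteq\{1,\dots,n\}$, write $U_T=\prod_{j\in T}U_{a_j}$ and $\pi(T)=k^{-|T|}(1-1/k)^{n-|T|}$. Then every non-negative $\psi\in L^p(G)$ satisfies
$$\|K_{a_1}\cdots K_{a_n}\psi\|_p\ll P^{n\delta}\prod_T\|U_T\psi\|_p^{\pi(T)}.$$
The implicit constant depends only on $k$, $n$, $\delta$ and $L$.
\end{theorem}

The right hand side involves only linear variables, and in our applications it is estimated by linear algebra or by Diophantine approximation.

\section{Incidences with smooth $k$th powers}
We begin with a sieve estimate, which limits how often a shifted power can fall in many prescribed residue classes.

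\begin{lemma}\label{l3.1}
Fix $B$, let $H$ be large, and suppose that $1\le Z\le H^k$ and $H^{8k}\le X\le H^B$. For each prime $m\in(H,2H]$, let $\calC_m$ be a set of at most $2^{k+1}Z$ classes modulo $m^k$, and let $\omega(n)$ count the primes $m$ with $n\bmod m^k\in\calC_m$. There is a constant $C=C(k,B)$ such that, uniformly for $d\in\Z$,
$$\#\{1\le x\le X:\omega(d+x^k)>CZ^{1/k}\}\ll_{k,B}X^{1-1/(32k)}.$$
\end{lemma}

\begin{proof}
Let $\chi_m$ be the indicator function of the integers $x$ with $m\nmid x$ and $d+x^k\bmod m^k\in\calC_m$. It has period $m^k$. A unit has at most $k$ roots of order $k$ modulo $m^k$, so the mean $\pi_m$ of $\chi_m$ is $O(ZH^{-k})$. Hence
$$\Sigma=\sum_m\pi_m\ll ZH^{1-k}\le Z^{1/k}.$$
At most $B$ of the primes divide any $x\le X$, so that $\omega(d+x^k)\le B+\sum_m\chi_m(x)$. Choose an even integer $l$ with $H^{4kl}\le X\le H^{8kl}$.

Suppose first that $Z<H^{k/2}$, so that $\Sigma\ll H^{-1/2}$. If $C\ge B+l$, each $x$ to be counted has $\chi_m(x)=1$ for $l$ distinct primes. Since $(2H)^{kl}\le X$, the Chinese remainder theorem bounds the number of such $x$ by $2X\Sigma^l\ll XH^{-l/2}$.

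Suppose next that $Z\ge H^{k/2}$. A product of $l$ functions $\chi_m-\pi_m$ has period at most $(2H)^{kl}$, and has mean zero if some prime occurs just once. Expanding the power, we find that
$$\sum_{x\le X}\Bigl(\sum_m\chi_m(x)-\Sigma\Bigr)^l\ll X(1+\Sigma)^{l/2}+H^{(k+1)l}\ll XZ^{l/(2k)}.$$
For large $C$, the number of $x$ to be counted is therefore $\ll XZ^{-l/(2k)}\le XH^{-l/4}$. In both cases the lemma follows from $H^l\ge X^{1/(8k)}$.
\end{proof}

Let $\calA(X)$ be the set of natural numbers $yc\le X$ in which $y\le Y$ and $c$ is a product, possibly empty, of primes from $\calP$. Note that $\rho$ is supported in $\calA(P)$. For finite sets $D,E\subset\Z$, put
$$I_X(D,E)=\#\{(d,x)\in D\times\calA(X):d+x^k\in E\}.$$

\begin{lemma}\label{l3.2}
Uniformly in $D$, $E$ and $1\le X\le P$, one has
\begin{equation}\label{3.1}
I_X(D,E)\ll P^\eps\bigl(Y|D|^{1/k}|E|\bigr)^{1/p'}\bigl(X|D|\bigr)^{1/p}.
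\end{equation}
\end{lemma}

\begin{proof}
We prove (\ref{3.1}) for $X\le\min\{P,YM^j\}$ by induction on $j=0,1,\dots,L$. We may suppose $D$ non-empty. The trivial bounds $I_X\le X|D|$ and $I_X\le X|E|$ dispose of the case $j=0$. For $X>Y$ they likewise dispose of the pairs with $x\le Y$.

In each remaining pair one has $x=mx'$, with $m\in\calP$ and $x'\in\calA(X/m)$. Sort the primes into intervals $(H,2H]$ with $M\le H\le M^2$. When $m\in(H,2H]$ and $c$ is a class modulo $m^k$ meeting $D$, attach to $c$ the power of two $Z$ for which
$$Z\le\min\{H^k,|D|/|D\cap c|\}<2Z.$$
There are $O((\log P)^2)$ choices for $(H,Z)$. Fix one, and let $\calC_m$ be the set of classes to which $Z$ is attached, taking $\calC_m$ empty when $m\notin\calP$. Each $c\in\calC_m$ has $|D\cap c|\le|D|/Z$. If $2Z\le H^k$ it also has $|D\cap c|>|D|/(2Z)$, so that $|\calC_m|\le2Z$. Otherwise $|\calC_m|\le(2H)^k\le2^{k+1}Z$. Since $H^{8k}\le Y<X\le H^{2L}$, Lemma \ref{l3.1} applies.

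It suffices to count the pairs in which, for some $m$, one has $x\in m\calA(X/H)$ and $d\bmod m^k\in\calC_m$. Let $E^*$ be the set of $n\in E$ with $\omega(n)\le CZ^{1/k}$. The number of pairs with $d+x^k\in E\setminus E^*$ is at most $X|E|$, and by Lemma \ref{l3.1} it is also $O(X^{1-1/(32k)}|D|)$. It is therefore
$$\ll(X|E|)^{1/p'}\bigl(X^{1-1/(32k)}|D|\bigr)^{1/p}\le|E|^{1/p'}(X|D|)^{1/p},$$
because $p'/p=40k-1>32k$. This is acceptable.

In the other pairs, $d$ and $d+x^k\in E^*$ lie in one class $c\in\calC_m$. Subtract a representative of $c$ from $D\cap c$ and from $E^*\cap c$, divide by $m^k$, and call the resulting sets $D_{m,c}$ and $E_{m,c}$. Then
$$\sum_{m,c}|D_{m,c}|\le H|D|\quad\text{and}\quad\sum_{m,c}|E_{m,c}|=\sum_{n\in E^*}\omega(n)\le CZ^{1/k}|E|.$$
By the inductive hypothesis and H\"older's inequality, the number of these pairs is at most
\begin{align*}
\sum_{m,c}I_{X/H}(D_{m,c},E_{m,c})&\ll P^\eps\sum_{m,c}\bigl(Y(|D|/Z)^{1/k}|E_{m,c}|\bigr)^{1/p'}\bigl(XH^{-1}|D_{m,c}|\bigr)^{1/p}\\
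&\ll P^\eps\bigl(Y|D|^{1/k}|E|\bigr)^{1/p'}(X|D|)^{1/p}.
\end{align*}
Both $H$ and $Z$ have cancelled, and the induction is complete.
\end{proof}

\section{The proof of the comparison theorem}
We first take $G=\Z$, and write $K=K_1$ and $U=U_1$. Lemma \ref{l3.2} gives
\begin{equation}\label{4.1}
\langle Ku,v\rangle\ll P^{\eps}Y^{1/p'}\|u\|_p^{1-1/k}\bigl(N^{-1/p'}\|u\|_1\bigr)^{1/k}\|v\|_{p'}
\end{equation}
when $u$ and $v$ are positive multiples of indicator functions of finite sets. A non-negative function supported on at most $2N$ points is majorised by a sum of $O(\log P)$ such functions, each having all its $\ell^q$ norms bounded by a constant times those of the original function. To see this, take dyadic level sets, grouping together all values below $N^{-1}$ times the maximum. Hence, if $u\ge0$ is supported on $N$ consecutive integers, then (\ref{4.1}) holds for all $v\ge0$. For such $u$ we have $\|u\|_1=\|Uu\|_1\le(2N)^{1/p'}\|Uu\|_p$, and so
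\begin{equation}\label{4.2}
\|Ku\|_p\ll P^\delta\|u\|_p^{1-1/k}\|Uu\|_p^{1/k}.
\end{equation}
Now split a general $u\ge0$ into pieces $u_i$ supported on consecutive blocks of $N$ integers. No point lies in the support of more than two of the $Ku_i$, and $\sum_i\|Uu_i\|_p^p\le\|Uu\|_p^p$. Summing $p$th powers by H\"older's inequality, we see that (\ref{4.2}) holds for every non-negative $u\in\ell^p(\Z)$.

Next let $a\in G$ and $\psi\ge0$. For $t\in G$ and a large integer $B$, put $u_t(n)=\psi(t+na)$ for $-N\le n\le B$, and $u_t(n)=0$ otherwise. Then $Ku_t(n)=K_a\psi(t+na)$ for $0\le n\le B$, while $Uu_t(n)$ is at most $U_a\psi(t+na)$ and vanishes outside $[-N,B+N]$. Apply (\ref{4.2}) to $u_t$, raise to the $p$th power, and integrate over $t$ using H\"older's inequality. On dividing by $B$ and letting $B\to\infty$, we obtain
$$\|K_a\psi\|_p\ll P^\delta\|\psi\|_p^{1-1/k}\|U_a\psi\|_p^{1/k}.$$
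This is the case $n=1$ of Theorem \ref{t2.1}. For general $n$, put $K'=K_{a_1}\cdots K_{a_{n-1}}$. Then
$$\|K_{a_n}K'\psi\|_p\ll P^\delta\|K'\psi\|_p^{1-1/k}\|K'U_{a_n}\psi\|_p^{1/k},$$
and the theorem follows by induction, applied to $\psi$ and to $U_{a_n}\psi$.

\section{Exponential sums and multipliers}
For $1\le X\le P$, let $\grM(X)$ be the set of real $\alpha$ with $|q\alpha-a|\le X/N$ for some coprime integers $a$ and $q$ with $1\le q\le X$. Write
$$f(\alpha)=\frac1R\sum_{x\le P}\rho(x)e(\alpha x^k),\quad S(a/q)=\frac1q\sum_{x=1}^qe(ax^k/q),\quad v(\beta)=\int_0^1e(\beta t^k)\d t.$$
We recall from \cite[Chapters 2, 4 and 7]{Vau2} that $S(a/q)\ll q^{-1/k}$ when $(a,q)=1$, and $v(\beta)\ll(1+|\beta|)^{-1/k}$. It matters later that the exponent in (\ref{5.3}) does not depend on $\delta$.

\begin{lemma}\label{l5.1}
When $\alpha=a/q+\beta/N$, with $(a,q)=1$, $q\le M$ and $q|\beta|\le M$, one has
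\begin{align}
f(\alpha)&=S(a/q)v(\beta)+O(MP^{-\delta/2}),\label{5.1}\\
f(\alpha)&\ll q^{-1/k}(1+|\beta|)^{-1/k}.\label{5.2}
\end{align}
When $1\le X\le P$ and $\alpha\notin\grM(X)$, one has
\begin{equation}\label{5.3}
f(\alpha)\ll P^\eps X^{-1/k^4}.
\end{equation}
\end{lemma}

\begin{proof}
Each product $c=m_1\cdots m_L$ is coprime to $q$. Sorting $y$ into classes modulo $q$ and summing by parts, we get
$$\sum_{y\le P/c}e(\alpha c^ky^k)=(P/c)S(a/q)v(\beta)+O(q(1+|\beta|)).$$
Since $P/c\ge P^{\delta/2}\ge M^2$, summation over the tuples gives (\ref{5.1}) and (\ref{5.2}).

For (\ref{5.3}) we use Vinogradov's bilinear method. Write $x=x_1x_2$, with $x_1=m_1\cdots m_{L/2}$. Divide the range of $x_1$ dyadically, and remove the condition $x_2\le P/x_1$ by Fourier inversion. At the cost of a power of $\log P$, it suffices to bound sums
$$\Xi=\sum_{x_1\le X_1}\Bigl|\sum_{x_2\le X_2}c(x_2)e(\alpha x_1^kx_2^k)\Bigr|,$$
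with $c(x_2)\ll1$, $X_1X_2\asymp P$ and $X_i\ge P^{1/3}$. Put $u=k(k+1)/2$. Two applications of H\"older's inequality, each with exponent $u$, give
$$\Xi^{u^2}\ll P^{u(u-1)}\Bigl|\sum_{n_1,n_2}r_1(n_1)r_2(n_2)e(\alpha n_1n_2)\Bigr|,$$
where $|r_i(n)|$ is at most the number of representations of $n$ by $u$ $k$th powers of natural numbers up to $X_i$. Vinogradov's mean value theorem \cite{BDG,Woo} gives $\sum_n|r_i(n)|^2\ll X_i^{2u-k+\eps}$. By Dirichlet's theorem there are coprime $a$ and $q$ with $X<q\le N/X$ and $|\alpha-a/q|\le q^{-2}$. The squared operator norm of the matrix $(e(\alpha n_1n_2))$ is then
$$\ll\sum_{|h|\le uX_1^k}\min\{X_2^k,\|\alpha h\|^{-1}\}\ll N^{1+\eps}\bigl(q^{-1}+X_1^{-k}+X_2^{-k}+q/N\bigr)\ll N^{1+\eps}X^{-1}.$$
Thus $\Xi^{2u^2}\ll P^{2u^2+\eps}X^{-1}$, and (\ref{5.3}) follows since $2u^2\le k^4$.
\end{proof}

We now fix the major arcs. Put $Q=P^{1/(80k)}$ and $\xi=2Q/N$. Let $\chi:\R\to[0,1]$ be smooth and even, supported in $[-1,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Define
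$$w(\alpha)=\sum_\beta\chi((\alpha-\beta)/\xi)\quad\text{and}\quad g(\alpha)=|f(\alpha)|w(\alpha),$$
where $\beta$ runs over the rationals of denominator at most $Q$. Then $0\le w\le1$, and $w=1$ on $\grM(Q)$. The next proof follows Bourgain's treatment of large values \cite{Bou1}.

\begin{lemma}\label{l5.2}
For fixed $t>2k$, one has $\sum_{l=1}^N\sup_{l-1\le N\alpha\le l}g(\alpha)^t\ll1$.
\end{lemma}

\begin{proof}
It suffices to bound the sum of $g^t$ over a set of points that are $1/N$-separated modulo $1$. Let $h(\alpha)=P^{-1}\sum_{x\le P}e(\alpha x^k)$. On $\grM(P)$ one has $h(\alpha)\ll(q+N|q\alpha-a|)^{-1/k}$ by \cite[Theorems 4.1 and 4.2]{Vau2}, and elsewhere $h(\alpha)\ll P^{\eps-1/(k(k-1))}$ by \cite[Theorem 5]{Bou2}. Hence $|h|^k\ll P^{-1/k}+\Phi$, where
$$\Phi(\alpha)=\sum_{q\le P}q^{-1}\sum_{a=1}^q(1+N\|\alpha-a/q\|)^{-1}.$$
One has $\widehat\Phi(0)\ll P^{1+\eps}/N$. For $n\ne0$ only the divisors $q$ of $n$ contribute to $\widehat\Phi(n)$, each $O(\min\{N^{-1}\log P,|n|^{-1}\})$, so that $\widehat\Phi(n)\ll P^\eps/N$.

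Suppose that $|f|>\gamma\ge P^{-1/(4k^2)}$ at $J$ of our points $\alpha_i$. Aligning phases and applying Cauchy's inequality in $x$, we get $\gamma^2J^2\ll\sum_{i,j}|h(\alpha_i-\alpha_j)|$. By H\"older's inequality,
$$\gamma^{2k}J^2\ll P^{-1/k}J^2+\sum_{i,j}\Phi(\alpha_i-\alpha_j).$$
Let $E$ be the union of the intervals of length $1/N$ centred at the $\alpha_i$. By Parseval's identity, the last sum is
$$\ll N^2\int_E\int_E\Phi(\alpha-\alpha')\d\alpha\d\alpha'\ll P^{1+\eps}N^{-1}J^2+P^\eps J.$$
It follows that $J\ll P^\eps\gamma^{-2k}$. Only $O(Q^3)$ points lie in the support of $w$, and $Q^3P^{-1/(2k)}\le1$. The sum of $g^{2k}$ over all the points is therefore $O(P^\eps)$. By (\ref{5.3}), the points outside $\grM(M)$ contribute $o(1)$ to the sum of $g^t$. By (\ref{5.2}), the others contribute $\ll\sum_qq^{1-t/k}\ll1$.
\end{proof}

Let $\Pi$ be the convolution operator on $\Z$ with multiplier $w$. Its kernel is real and summable. The next lemma is a case of the multiplier theorem of Ionescu and Wainger \cite{IW}, in the form due to Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW}. We include a short proof.

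\begin{lemma}\label{l5.3}
The norm of $\Pi$ on $\ell^{80k}(\Z)$ is $O(P^\eps)$.
\end{lemma}

\begin{proof}
Put $n=80k$, and let $u$ be finitely supported. Then $\Pi u(t)=\sum_\beta u_\beta(t)e(\beta t)$, where $\beta$ runs modulo $1$ and
$$u_\beta(t)=\sum_xu(x)e(-\beta x)\,\xi\widehat\chi(\xi(t-x)).$$
The function $u_\beta$ has frequencies in $[-\xi,\xi]$. A signed sum of $n$ of the fractions $\beta$ is either an integer or at distance at least $Q^{-n}>n\xi$ from the integers. Therefore
$$\|\Pi u\|_n^n=\sum_t\int\Bigl|\sum_\beta u_\beta(t)e(\beta z)\Bigr|^n\d z,$$
where $z$ runs over the product of the rings $\Z_\varpi$, for $\varpi$ prime, with Haar probability measure. Let $V_d(t,z)$ be the part of the inner sum in which the denominator of $\beta$ has radical $d$. It depends only on the components of $z$ at primes dividing $d$, and has mean zero in each. In the expansion of the $n$th power, a tuple $(d_1,\dots,d_n)$ thus survives only if no prime divides exactly one $d_i$. For $I\subseteq\{1,\dots,n\}$ with $|I|\ge2$, let $h_I$ be the product of the primes that divide $d_i$ precisely when $i\in I$.

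Let $\Omega$ be the disjoint union, over squarefree $h$, of the probability spaces $\prod_{\varpi\mid h}\Z_\varpi$. Put $l=2^{n-1}-1$. For $\omega_i=(h_i,z_i)\in\Omega$, define $V(t;\omega_1,\dots,\omega_l)$ to be $V_{h_1\cdots h_l}(t,(z_1,\dots,z_l))$ when the $h_i$ are pairwise coprime, and $0$ otherwise. Then
$$\|\Pi u\|_n^n\le\sum_t\int\prod_{i=1}^n|V(t;(\omega_I)_{I\ni i})|\prod_I\d\omega_I.$$
The variable $\omega_I$ occurs in $|I|$ factors. Apply H\"older's inequality to these variables in increasing order of $|I|$, and finally to $t$. This bounds $\|\Pi u\|_n$ by a mixed norm of $V$ whose exponents lie in $[2,n]$, do not decrease from the inside outwards, and end with $n$. The vector of their reciprocals is a convex combination of vectors $(\frac12,\dots,\frac12,0,\dots,0)$, in which $(\frac12,\dots,\frac12)$ has weight $2/n$. By the Riesz--Thorin theorem for mixed norms \cite{BP}, it suffices to show that $u\mapsto V$ has norm $O(P^\eps)$ from $\ell^2$ to $L^2$, and from $\ell^\infty$ to $L^\infty(L^2)$, where any number of the $\omega_i$ are inner variables. The first bound follows from Parseval's identity and the divisor bound.

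For the second, suppose that $|u|\le1$. Fix $t$ and the outer variables, and let these determine the modulus $d$ and the point $z$. The square of the inner norm is
$$\ll P^\eps\sum_{\beta'}\Bigl|\sum_{\beta''}u_{\beta'+\beta''}(t)e(\beta''z)\Bigr|^2.$$
Here the denominator $q'$ of $\beta'$ is coprime to $d$, the denominator $q''$ of $\beta''$ has radical $d$, and $q'q''\le Q$. There are $O(P^\eps)$ choices for $q''$. For each, the sum over $\beta''$ produces the Ramanujan sum $\sum_{m\mid(q'',z-x)}m\,\mu(q''/m)$. By Cauchy's inequality, it remains to observe that for $m\mid q''$ one has
$$\sum_{\beta'}\Bigl|\sum_{x\equiv z\ ({\rm mod}\ m)}u(x)e(-\beta'x)\,m\xi\widehat\chi(\xi(t-x))\Bigr|^2\ll1.$$
This follows from the large sieve inequality, applied to blocks of about $(m\xi)^{-1}\ge Q^2$ consecutive terms, since the points $m\beta'$ are $Q^{-2}$-separated and $\widehat\chi$ decays rapidly.
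\end{proof}

\section{The removal of the minor arcs}
Put $\sigma=1/(80k^5)$, and from now on take $\delta=\sigma/(4sp')$. By (\ref{5.3}), the operator $(1-\Pi)K$ has norm $O(P^{\eps-\sigma})$ on $\ell^2$. By Lemma \ref{l5.3} and duality, both $\Pi$ and $(1-\Pi)K$ have norm $O(P^\eps)$ on $\ell^{80k/(80k-1)}$. We interpolate to reach $\ell^p$, giving the space $\ell^2$ the weight $1/(p'-1)>1/p'$.

For $a\in G$, let $\Pi_a$ act by the kernel of $\Pi$ along the multiples of $a$. The transference principle \cite{CW} states that a summable kernel, acting in this way on $L^p(G)$, has norm no larger than it has on $\ell^p(\Z)$. Hence
\begin{equation}\label{6.1}
\|\Pi_a\|_{p\to p}\ll P^\eps\quad\text{and}\quad\|(1-\Pi_a)K_a\|_{p\to p}\ll P^{\eps-\sigma/p'}.
\end{equation}

Call an $r\times n$ matrix $A'$, with $n\le s$, \emph{robust} if $\grD(A';1/k)\le2k^{-12}$. If the columns of $A$ are assigned at random to two matrices $A_1$ and $A_2$, the expectation of $\grD(A_1;1/k)+\grD(A_2;1/k)$ is $2\grD(A;1/(2k))$. So every matrix with $\grD(A;1/(2k))\le k^{-12}$ splits into two robust matrices.

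\begin{lemma}\label{l6.1}
Let $\Delta$ be the codimension function of a robust $r\times n$ matrix. Suppose that $a_1,\dots,a_n\in G$, $\psi\ge0$ and $V>0$ satisfy $\|U_T\psi\|_p\ll P^\eps VN^{\Delta(T)/p'}$ for all $T$. Define
\begin{equation}\label{6.2}
\mu=K_{a_1}\cdots K_{a_n}\psi\quad\text{and}\quad\nu=\Pi_{a_1}\cdots\Pi_{a_n}\mu.
\end{equation}
Then $\|\mu-\nu\|_p\ll VP^{-\sigma/(4p')}$.
\end{lemma}

\begin{proof}
Define $\mu^{(j)}$ like $\mu$, but omitting $K_{a_j}$. Deleting a column multiplies $\grD(\,\cdot\,;1/k)$ by at most $(1-1/k)^{-1}\le3/2$. Since $3k^{-11}<\sigma/3$, Theorem \ref{t2.1} gives
$$\|\mu^{(j)}\|_p\ll P^{n\delta+\eps}VN^{3k^{-12}/p'}\ll VP^{\eps+7\sigma/(12p')}.$$
Now apply (\ref{6.1}) to the identity
$$\mu-\nu=\sum_{j=1}^n\Pi_{a_1}\cdots\Pi_{a_{j-1}}(1-\Pi_{a_j})K_{a_j}\mu^{(j)}.\qedhere$$
\end{proof}

Robustness also supplies enough independent columns for the major arcs. Write
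$$t_0=2k+1/r\quad\text{and}\quad\kappa=(2kr+1)/(kr+1),$$
and note that $1<\kappa<2$.

\begin{lemma}\label{l6.2}
A robust matrix has sets $B_1,\dots,B_{kr+1}$, each indexing $r$ independent columns, such that for all $g_1,\dots,g_n\in[0,1]$ one has
$$\prod_{j=1}^ng_j^\kappa\le\sum_{l=1}^{kr+1}\prod_{j\in B_l}g_j^{t_0}.$$
\end{lemma}

\begin{proof}
Suppose that at most $ki$ columns lie outside some subspace of codimension $i\ge1$. Then $\grD(\,\cdot\,;1/k)$ is at least the expectation of $\max\{0,i-Z_1-\dots-Z_i\}$, where the $Z_l$ are independent binomial variables with parameters $k$ and $1/k$. By Jensen's inequality, applied to $Z_2,\dots,Z_i$, this is at least $(1-1/k)^k>1/4$, contrary to robustness.

Hence, if each column is repeated $r$ times, at least $r(ki+1)\ge(kr+1)i$ vectors lie outside each subspace of codimension $i\ge1$. Edmonds' theorem \cite{Edm} states that a family with at least $mi$ vectors outside every subspace of codimension $i$, for each $i$, contains $m$ disjoint bases. We obtain $kr+1$ bases, with each original column in at most $r$ of them. Since $\kappa=t_0r/(kr+1)$, the left hand side is at most the geometric mean of the terms on the right.
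\end{proof}

\section{The major arcs}
In this section $G=\R^r$. Fix an even, smooth, non-negative function $\psi$ of integral $1$, with compact support in $|t|<\tau/2$. For Theorems \ref{t1} and \ref{t3} we take $\tau=1$ and $b=0$. We write $\widehat\psi(\alpha)=\int\psi(t)e(\alpha\cdot t)\d t$ and $\Lambda_j=\Lambda_j(\alpha)=a_j\cdot\alpha$.

Let $a_1,\dots,a_n$ be the columns of a robust matrix. Lemma \ref{l5.2} gives $\int_0^1g^{t_0}\ll1/N$. Apply Lemma \ref{l6.2}, and in each term take the $\Lambda_j$ with $j\in B_l$ as new variables. For any fixed rapidly decreasing weight $W\ge0$, we obtain
\begin{equation}\label{7.1}
\int_{\R^r}W(\alpha)\prod_{j=1}^ng(\Lambda_j)^\kappa\d\alpha\ll N^{-r}.
\end{equation}
Define $\mu$ and $\nu$ by (\ref{6.2}), and put $\tilde\mu(t)=N^r\mu(Nt)$ and $\tilde\nu(t)=N^r\nu(Nt)$. Let $\kappa'>2$ be conjugate to $\kappa$.

\begin{lemma}\label{l7.1}
One has $\|\tilde\mu-\tilde\nu\|_p=o(1)$ and $\|\tilde\nu\|_2+\|\tilde\nu\|_{\kappa'}\ll1$.
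\end{lemma}

\begin{proof}
A maximal independent set of columns indexed by $T$ generates a lattice of rank $r-\Delta(T)$, so $\|U_T\psi\|_\infty\ll N^{\Delta(T)-r}$. As $\|U_T\psi\|_1=1$, we may apply Lemma \ref{l6.1} with $V=N^{-r/p'}$, and the first assertion follows on rescaling. Since $|\widehat\nu|=|\widehat\psi|\prod_jg(\Lambda_j)\le1$, the second follows from (\ref{7.1}), Plancherel's theorem and the Hausdorff--Young inequality.
\end{proof}

Theorem \ref{t3} is now immediate. The function $\tilde\mu$ has integral $1$ and is supported in a fixed ball, so Lemma \ref{l7.1} gives $\|\tilde\mu\|_p\ll1$. By H\"older's inequality, the support of $\mu$ has measure $\gg N^r$. It is covered by unit cubes centred at the values of $F$, and the theorem follows.

We turn to Theorems \ref{t1} and \ref{t2}. By the implicit function theorem, $F$ has a non-singular real zero with no vanishing coordinate. After changing the signs of some variables and rescaling, we may suppose that it lies in $(0,1)^s$. Split $A$ into two robust matrices, and let $\mu_i,\nu_i$ $(i=1,2)$ be the corresponding functions. With $\phi=\psi*\psi$, we have
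$$\mu_1*\mu_2(b)=R^{-s}\sum_{\bfx}\rho(x_1)\cdots\rho(x_s)\phi(b-F(\bfx)).$$
Both theorems therefore follow from the bound $N^r\mu_1*\mu_2(b)\gg1$, which the next two lemmata supply.

\begin{lemma}\label{l7.2}
One has $N^r\mu_1*\mu_2(b)\ge N^r\nu_1*\nu_2(b)-o(1)$.
\end{lemma}

\begin{proof}
Fix $B\ge1$, and let $\mu_i^*$ and $\nu_i^*$ be obtained from $\tilde\mu_i$ and $\tilde\nu_i$ by truncating their values to $[-B,B]$. By Lemma \ref{l7.1},
$$\|\mu_i^*-\nu_i^*\|_2^2\le(2B)^{2-p}\|\tilde\mu_i-\tilde\nu_i\|_p^p=o(1)\quad\text{and}\quad\|\nu_i^*-\tilde\nu_i\|_2^2\ll B^{2-\kappa'}.$$
Since $\tilde\mu_i\ge\mu_i^*\ge0$, Cauchy's inequality gives, at every point,
$$\tilde\mu_1*\tilde\mu_2\ge\mu_1^**\mu_2^*=\tilde\nu_1*\tilde\nu_2+O(B^{1-\kappa'/2})+o(1).$$
Evaluate at $b/N$, and take $B$ arbitrarily large.
\end{proof}

\begin{lemma}\label{l7.3}
Under the hypotheses of Theorem \ref{t1} or Theorem \ref{t2}, the quantity $N^r\nu_1*\nu_2(b)$ tends to a positive limit.
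\end{lemma}

\begin{proof}
By Fourier inversion,
\begin{equation}\label{7.2}
N^r\nu_1*\nu_2(b)=N^r\int_{\R^r}\widehat\phi(\alpha)e(-\alpha\cdot b)\prod_{j=1}^sf(\Lambda_j)w(\Lambda_j)\d\alpha.
\end{equation}
Cauchy's inequality and (\ref{7.1}) show that, for rapidly decreasing $W\ge0$,
\begin{equation}\label{7.3}
N^r\int_{\R^r}W(\alpha)\prod_{j=1}^sg(\Lambda_j)^{\kappa/2}\d\alpha\ll1.
\end{equation}
Fix a large number $X_0$. By (\ref{5.2}) and (\ref{5.3}), we have $g\ll X_0^{-1/k}$ outside $\grM(X_0)$ once $P$ is large. So the integral of the absolute value in (\ref{7.2}), taken over the $\alpha$ for which $|\alpha|>X_0$ or some $\Lambda_j\notin\grM(X_0)$, is $O(X_0^{-(2-\kappa)/(2k)})$.

Let $\Gamma$ be the set of $\gamma\in\R^r$ with every $\Lambda_j(\gamma)$ rational. For a natural number $X$, let $\Gamma(X)$ be the finite subset on which $|\gamma|\le X$ and every $X!\,\Lambda_j(\gamma)$ is an integer, and put
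$$\grK(X)=\{\gamma+\beta/N:\gamma\in\Gamma(X),\ |\beta|\le X\}.$$
For the remaining $\alpha$, the vector $(\Lambda_j(\alpha))_j$ is within $X_0/N$ of one of finitely many fixed rational vectors. When $P$ is large, that rational vector must belong to the row space of $A$. As $A$ has rank $r$, these $\alpha$ lie in $\grK(X)$ whenever $X$ is large in terms of $X_0$. For fixed $X$, it follows from (\ref{5.1}) that the contribution of $\grK(X)$ to (\ref{7.2}) tends to
$$\Bigl(\sum_{\gamma\in\Gamma(X)}\widehat\phi(\gamma)e(-\gamma\cdot b)\prod_{j=1}^sS(\Lambda_j(\gamma))\Bigr)\int_{|\beta|\le X}\prod_{j=1}^sv(\Lambda_j(\beta))\d\beta.$$
The same calculation, applied to (\ref{7.3}), shows that
$$\sum_{\gamma\in\Gamma}W(\gamma)\prod_j|S(\Lambda_j(\gamma))|<\infty\quad\text{and}\quad\int_{\R^r}\prod_j|v(\Lambda_j(\beta))|\d\beta<\infty$$
for every positive, continuous, rapidly decreasing $W$. Letting $X$ and then $X_0$ tend to infinity, we conclude that (\ref{7.2}) tends to $\grS\grJ$, the product of the completed sum and integral.

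The number $\grJ$ is the value at $0$ of the continuous density of $F(\bfx)$, for $\bfx$ uniformly distributed on $[0,1]^s$. Since $F$ is a submersion at an interior zero, this density is bounded below near $0$, and so $\grJ>0$.

In Theorem \ref{t2} we have $\Gamma=\{0\}$, and $\grS=1$. In Theorem \ref{t1} we have $\Gamma=\Q^r$ and $b=0$. Poisson summation gives $\sum_{n\in\Z^r}\widehat\phi(\gamma+n)=\phi(0)>0$, so that
$$\grS=\phi(0)\sum_{\gamma\in\Q^r/\Z^r}\prod_jS(\Lambda_j(\gamma))=\phi(0)\prod_\varpi\lim_{h\to\infty}\frac{\#\{\bfx\bmod\varpi^h:F(\bfx)\equiv0\}}{\varpi^{h(s-r)}}.$$
The product converges absolutely, and Hensel's lemma shows that each factor is positive. Thus $\grS>0$ in both cases.
\end{proof}

This completes the proofs of Theorems \ref{t1} and \ref{t2}.

\section{Algebraic coefficients}
We use two theorems of Schmidt \cite{Sch}. If $1,a_1,\dots,a_n$ are real algebraic numbers, linearly independent over $\Q$, then for non-zero $\mathbf h\in\Z^n$ and non-zero $h\in\Z$ one has
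\begin{equation}\label{8.1}
\|h_1a_1+\dots+h_na_n\|\gg|\mathbf h|^{-n-\eps}\quad\text{and}\quad\max_j\|ha_j\|\gg|h|^{-1/n-\eps}.
\end{equation}

Assume the hypotheses of Theorem \ref{t4}. Take $G=\R/\Z$, and let $\psi$ be a fixed smooth non-negative bump, rescaled to have integral $1$ and support in $\|t\|<\frac12P^{-\zeta}$. By (\ref{1.1}), any highly non-singular $r\times s$ matrix splits into two robust matrices. Split the numbers $a_j$ accordingly, and consider either part, with $\mu$ and $\nu$ as in (\ref{6.2}) and $\Delta(T)=\max\{0,r-|T|\}$. The first bound of (\ref{8.1}) gives
$$\|U_T\psi\|_\infty\ll P^\zeta N^{-|T|}\bigl(1+P^{-\zeta}N^{|T|+\eps}\bigr)\ll N^{\Delta(T)+\eps}.$$
Lemma \ref{l6.1}, with $V=1$, therefore shows that $\|\mu-\nu\|_p=o(1)$.

We claim that $\|\nu-1\|_2=o(1)$. One has $\widehat\nu(0)=1$ and $|\widehat\nu(h)|=|\widehat\psi(h)|\prod_jg(ha_j)$. Fix $\zeta'$ with $\zeta<\zeta'<kr$. The frequencies with $|h|>P^{\zeta'}$ are negligible, by the decay of $\widehat\psi$. For any set $B$ of $r$ indices, the second bound of (\ref{8.1}) shows that the points $(ha_j)_{j\in B}$ with $|h|\le P^{\zeta'}$ are more than $1/N$ apart in $(\R/\Z)^r$. Lemmata \ref{l5.2} and \ref{l6.2} then give
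$$\sum_{|h|\le P^{\zeta'}}|\widehat\nu(h)|^\kappa\ll1.$$
Suppose that $0<|h|\le P^{\zeta'}$, and that $ha_j\in\grM(P^\eta)$ for all $j\in B$. The product $q$ of the denominators satisfies $q\le P^{r\eta}$ and $\|qha_j\|\le P^{r\eta}/N$ for $j\in B$. When $\eta>0$ is small enough, this contradicts (\ref{8.1}). Hence (\ref{5.3}) gives $\widehat\nu(h)=o(1)$ uniformly for these $h$, and the claim follows because $\kappa<2$.

The functions $\mu_1$ and $\mu_2$ belonging to the two parts thus satisfy $\|\mu_i-1\|_1=o(1)$. Consequently
$$\mu_1*\mu_2(b)\ge\min\{\mu_1,1\}*\min\{\mu_2,1\}(b)\ge1-o(1).$$
The left hand side is at most $O(P^{\zeta-s})$ times the number of solutions counted in Theorem \ref{t4}, and that theorem follows.

\end{document}
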